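\documentclass[prb]{revtex4}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\X}{{\cal X}^{\varepsilon}}
\newcommand{\HH}{{\cal H}}
\newcommand{\bn}{{\bf n}}
\newcommand{\bh}{{\bf h}}
\newcommand{\be}{{\bf e}}

\begin{document}

\title{Global action-angle variables of the Landau-Lifshitz equation for a spin chain with full anisotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Action-angle variables of the fully anisotropic Landau-Lifshitz equation are constructed on the whole energy space, domain walls included, with no condition on the spectrum. The scattering map is proved to be a bijection onto an explicit set, and the flows of the conservative quantities translate the angles.
\end{abstract}

\maketitle

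\section{Introduction}

The Landau-Lifshitz (L-L) equation\cite{LL} with full anisotropy has an elliptic compatibility pair, due to Sklyanin, who also gave its action-angle variables\cite{Skl,FT}. Huang, Cai, Yan and Xu\cite{HCYX} derived such variables again and expressed the Hamiltonian through them. These calculations, and those for domain walls (see Ref.~\onlinecite{Mikhalev}), concern rapidly decreasing fields with finitely many simple eigenvalues. The inverse problem was posed on a torus by Mikhailov and Rodin\cite{Mik,Rod}, and was completed for Schwartz fields without solitons by Desiraju, Its and Prokhorov\cite{DIP}. As far as we know, the scattering data of a general field of finite energy have not been described.

In this paper they are described completely (Theorem~\ref{main}). The usual variables turn out to be insufficient, since a singular measure appears as a third kind of action. We then prove that the flows translate the angles (Theorem~\ref{flow}), and that the fields without solitons form a copy of $L^2$ (Theorem~\ref{homeo}). As an application, every solution is approximated by its soliton part uniformly in time (Theorem~\ref{approx}).

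\section{Landau-Lifshitz equation}

We consider
\begin{equation}\label{LL}
S_t=S\times S_{xx}+S\times JS,\qquad |S|=1,
\end{equation}
with $J={\rm diag}(J_1,J_2,J_3)$ and $J_1<J_2<J_3$. Put $\rho=\frac12\sqrt{J_3-J_1}$ and $\beta=\frac12\sqrt{J_3-J_2}$. With $\nabla=\delta/\delta S$, the Lie-Poisson bracket is
\begin{equation}
\{f,g\}=-\int S\cdot(\nabla f\times\nabla g)\,dx .
\end{equation}
The flow of $g$ is $f_t=\{g,f\}$, that is, $S_t=\nabla g\times S$. Eq.(\ref{LL}) is the flow of
\begin{equation}
H=\frac12\int\left(|S_x|^2+4\rho^2S_1^2+4\beta^2S_2^2\right)dx .
\end{equation}
If $H<\infty$, then $S\to(0,0,\pm1)$ at each end. After a rotation by $\pi$ about the first axis, if needed, $S_3(-\infty)=1$ and $S_3(+\infty)=\varepsilon=\pm1$. The set of all such fields, with the distance $\|S-\tilde S\|_{H^1}$, is denoted by $\X$.

\section{Jost solutions}

Eq.(\ref{LL}) is equivalent to $L_t=M_x-[L,M]$, where\cite{Skl}
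\begin{equation}\label{pair}
L=-i\sum_j\omega_jS_j\sigma_j,\qquad
M=-i\sum_j\omega_j(S\times S_x)_j\sigma_j+2i\sum_j\frac{\omega_1\omega_2\omega_3}{\omega_j}S_j\sigma_j .
\end{equation}
Here $(\omega_1,\omega_2,\omega_3)=\rho\,(1,{\rm dn}\lambda,{\rm cn}\lambda)/{\rm sn}\lambda$, with modulus $\sqrt{(J_2-J_1)/(J_3-J_1)}$. The poles form the lattice $\Lambda=2K\mathbb Z+2iK'\mathbb Z$. Writing $k=\omega_3$, we have
\begin{equation}
\omega_1^2=k^2+\rho^2,\qquad \omega_2^2=k^2+\beta^2,\qquad dk/d\lambda=-\omega_1\omega_2/\rho .
\end{equation}

We work in the strip $\Pi:\ -2K'<\im\lambda<0$, where $\im k>0$. Its reflection in the middle line is $\tau\lambda=\bar\lambda-2iK'$, and we set $f^\tau(\lambda)=\overline{f(\tau\lambda)}$ entry by entry. Then
\[
L(\lambda+2K)=L^\tau=\sigma_3L\sigma_3 .
\]
Functions on $\Pi$ are understood to be holomorphic, and identities on $\partial\Pi$ hold almost everywhere. We use freely the inner-outer factorization and Smirnov's maximum principle\cite{Gar}, carried to $\Pi$ by conformal mapping.

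Let $T(x,x')$ be the transfer matrix of $Y_x=LY$. On $\partial\Pi$ the $\omega_j$ are real, so $T\in SU(2)$. In $\Pi$ we have $|\im\omega_j|\le\im k$, because $2(\im\sqrt w)^2=|w|-\re w$ does not increase when a positive number is added to $w$. Hence
\begin{equation}\label{T}
\|T(x,x')\|\le e^{|x-x'|\im k}.
\end{equation}

For $S\in\X$ and $\lambda\in\Pi$, Appendix A gives unique solutions $\Phi=e^{-ikx}\phi$ and $\Psi=e^{ikx}\psi$ with the following limits. As $x\to-\infty$, $\phi\to(1,0)^T$. As $x\to+\infty$, $\psi\to(0,1)^T$ if $\varepsilon=1$, and $\psi\to(1,0)^T$ if $\varepsilon=-1$. By eq.(\ref{T}), $|\phi|,|\psi|\le1$. The matrix $F=(\phi,\psi)$ satisfies $F(x)=T(x,0)F(0)e^{ikx\sigma_3}$, and by uniqueness
\begin{equation}\label{sym}
F(\lambda+2K)=F^\tau=\sigma_3FD,\qquad D={\rm diag}(1,-\varepsilon).
\end{equation}

On $\partial\Pi$, $|\phi|$ is independent of $x$. Its Poisson integral majorizes $|\phi(x,\lambda)|$, which tends to $1$ as $x\to-\infty$. So $|\phi|=1$ on $\partial\Pi$, and likewise $|\psi|=1$. We define $a=\det F$ in $\Pi$, and $b=\psi(0)^*\phi(0)$ on $\partial\Pi$. On $\partial\Pi$,
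\begin{equation}\label{gram}
F(x)^*F(x)=\Gamma_x=\begin{pmatrix}1&e^{-2ikx}\bar b\\ e^{2ikx}b&1\end{pmatrix},\qquad |a|^2+|b|^2=1 .
\end{equation}

\section{Conservative quantities}

Take $\lambda=-is$ with $s>0$ small. Then $\omega_j=iy_j$, where $y_3=y\sim\rho/s$, $y_1=\sqrt{y^2-\rho^2}$ and $y_2=\sqrt{y^2-\beta^2}$. Thus $L=\bh\cdot\sigma$, with the real vector $\bh=(y_jS_j)$. If $\phi_x=(L+ik)\phi$, the unit vector $\bn=\phi^*\sigma\phi/|\phi|^2$ obeys
\begin{equation}\label{bloch}
(\ln|\phi|)_x=\bh\cdot\bn-y,\qquad \bn_x=2\bh-2(\bh\cdot\bn)\bn .
\end{equation}
We set $\HH(a)=\liminf_{s\to0}4y\ln(1/|a(-is)|)$.

\begin{lemma}\label{low}
Let $S$ be real and measurable, with $|S|\le1$, and let $\HH(a)<\infty$. Suppose that for each small $s$ some solution $\phi$ satisfies $|a(-is)|\le|\phi|\le1$ for all $x$. Then $|S|=1$ and $H(S)\le\HH(a)$.
\end{lemma}

\noindent{\it Proof.} By eq.(\ref{bloch}), $\int(y-\bh\cdot\bn)dx\le\ln(1/|a|)$ and $|\bn_x|^2=4|\bh|^2-4(\bh\cdot\bn)^2$. Since $\bh\cdot\bn\le y$,
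\[
4y(y-\bh\cdot\bn)\ge2y^2-2(\bh\cdot\bn)^2=\tfrac12|\bn_x|^2+2\rho^2S_1^2+2\beta^2S_2^2+2y^2(1-|S|^2).
\]
Integrate, and let $s\to0$ along a sequence realizing $\HH(a)$. The last term forces $|S|=1$. Also $|\bn-\bh/y|^2\le2(y-\bh\cdot\bn)/y$, so $\bn\to S$ in $L^2_{\rm loc}$. Weak lower semicontinuity gives the bound on $H$. \hfill$\Box$

\begin{lemma}\label{up}
For $S\in\X$ we have $\HH(a)=H(S)$. The vector $\bn$ of the Jost solution tends to $S$ uniformly as $s\to0$.
\end{lemma}

\noindent{\it Proof.} Put $\be=\bh/|\bh|$ and $r=|\bn-\be|$. As $s\to0$, $\be\to S$ uniformly and $\|\be_x\|_2\to\|S_x\|_2$. We have $r(-\infty)=0$ and
\[
(r^2/2)_x=\be_x\cdot(\be-\bn)-2|\bh|\,r^2(1-r^2/4),\qquad y_1\le|\bh|\le y .
\]
While $r\le1$, the right side is at most $|\be_x|^2/(6y_1)$. Hence $r^2=O(1/y)$ on the whole line. Integrating the same identity then gives $\|r\|_2\le(1+o(1))\|S_x\|_2/(2y)$. By Appendix A, $|\phi|\to|a|$ as $x\to+\infty$. Therefore
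\[
\ln\frac1{|a|}=\int\left(\frac{\rho^2S_1^2+\beta^2S_2^2}{y+|\bh|}+\frac{|\bh|r^2}{2}\right)dx\le(1+o(1))\frac{H}{4y}.
\]
The opposite inequality is Lemma~\ref{low}, since $|a|\le|\phi||\psi|\le|\phi|$. \hfill$\Box$

\section{Expression of $a(\lambda)$}

Let $a\not\equiv0$ be any function on $\Pi$ with $|a|\le1$ and
\begin{equation}\label{asym}
a(\lambda+2K)=a^\tau=\varepsilon a .
\end{equation}
Let $g_\Pi$ and $p$ be the Green function and the Poisson kernel of $\Pi$. For real $\lambda$, the sum of $p(\mu,\cdot)$ over the points of $(\lambda+\Lambda)\cap\partial\Pi$ is $\im\omega_3(\mu-\lambda)/(\pi\rho)$. Indeed, the difference is bounded and harmonic, with zero boundary values. Since $|a|$ is periodic, its boundary measure has no mass at the ends of the strip. The canonical factorization therefore reads
\begin{equation}\label{PJ}
\ln\frac1{|a(\mu)|}=\sum_ng_\Pi(\mu,\lambda_n)+\int_{[0,2K)}\im\omega_3(\mu-\lambda)\,[P\,d\lambda+d\nu],\qquad P=-\frac{\ln|a|^2}{2\pi\rho}.
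\end{equation}
Here $\lambda_n$ runs over the zeros with multiplicity, and $\nu\ge0$ is a singular measure.

We use the theorem on angular derivatives\cite{AC}: for a function bounded by $1$ in the disc, the limit of $-\ln|f(r\zeta)|/(1-r)$ at a boundary point $\zeta$ exists in $[0,\infty]$, and may be computed term by term in the canonical factorization. As $s\to0$,
\[
g_\Pi(-is,\lambda_n)/s\to2\pi p(\lambda_n,0),\qquad \im\omega_3(-is-\lambda)/s\to\omega_1\omega_2/\rho .
\]
By the symmetry of the zeros, the sum of all $2\pi p(\lambda_n,0)$ is the sum of $\im k(\lambda_n)/\rho$ over one period. Hence
\begin{equation}\label{trace}
\HH(a)=\int_{[0,2K)}4\omega_1\omega_2\,[P\,d\lambda+d\nu]+4\sum_{0\le\re\lambda_n<2K}\im k(\lambda_n).
\end{equation}
A formula of this type for the nonlinear Schr\"odinger equation is due to Koch and Tataru\cite{KT}. We call $a$ {\it admissible} if $\HH(a)<\infty$. In that case $\nu$ has no mass on $\Lambda$.

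The {\it actions} are $P$, $\nu$ and the zeros. They can be prescribed freely. Take any $P\ge0$, any singular $\nu\ge0$ and any $2K$-periodic, $\tau$-invariant set of zeros for which eq.(\ref{trace}) is finite. Then eq.(\ref{PJ}) converges, because $\omega_1\omega_2\ge\rho\beta$ on $[0,2K)$ and $\im k$ is at least a constant times the distance to $\partial\Pi$. It defines $a$ up to a constant phase.

We may choose this phase so that $a$ is real on the middle line. Then $a(\lambda+2K)=\varepsilon a$, where $\varepsilon=1$ or $-1$ according as the number of zeros per period on that line is even or odd. If it is odd, we multiply $a$ by $i$. This gives eq.(\ref{asym}), and determines $a$ up to sign.

\section{Scattering data}

Let $\theta$ be the inner factor of an admissible $a$. We write $f\equiv0$ if $f/\theta$ is bounded. A bounded function is {\it prime to} $\theta$ if the two have no nonconstant common inner divisor. Such a factor may be cancelled from a congruence.

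Consider fractions $c=u/v$ of bounded functions prime to $\theta$, with $u/v=u'/v'$ when $uv'\equiv u'v$. They form an abelian group ${\cal Q}(\theta)$; this arithmetic is familiar in operator theory\cite{Ber}. By $\phi\equiv c\psi$ we mean $v\phi\equiv u\psi$. For $x>0$ the inner function $e^{ikx}$ has no zeros, and its singular measure lies on $\Lambda$. It is therefore prime to $\theta$, and $e^{2ikx}c$ is defined for all real $x$.

If $\theta$ is a Blaschke product, $c$ is a list of Taylor polynomials, one at each zero, of degree less than the multiplicity and with nonzero constant term. Every such list occurs. To see this, let $\theta_n$ be $\theta$ with the zero $\lambda_n$ removed completely, and let $g_n$ be bounded with the required polynomial at $\lambda_n$. Take $v=\sum t_n\theta_n$ and $u=\sum t_ng_n\theta_n$, with $t_n>0$ decreasing fast enough.

Now let $S\in\X$. Neither column of $F(0)$ has a nonconstant inner divisor. For if $q$ divides $\phi(0)$, it divides $a$. For $x<0$ it also divides $e^{2ik|x|}\phi(x)=e^{ik|x|}T(x,0)\phi(0)$, by eq.(\ref{T}). Hence it divides $\phi(x)$, and $|q|\ge|\phi(x)|\to1$. The argument for $\psi$ is the same.

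At $x=0$ put $u=\phi_1+t\phi_2$ and $v=\psi_1+t\psi_2$, with $t$ constant. The greatest common divisors of $u$ and $\theta$ for different $t$ are pairwise prime divisors of $\theta$. So only countably many are nonconstant, and likewise for $v$. For any other $t$, $c=u/v$ belongs to ${\cal Q}(\theta)$, and $v\phi-u\psi=a\,(t,-1)^T\equiv0$. This congruence determines $c$ independently of $t$. Applying the bounded matrix $e^{ik|x|}T(x,0)$, we obtain
\begin{equation}\label{cong}
\phi(x)\equiv e^{2ikx}c\,\psi(x).
\end{equation}
By eq.(\ref{sym}),
\begin{equation}\label{bc}
b(\lambda+2K)=b^\tau=-\varepsilon b,\qquad c(\lambda+2K)=c^\tau=-\varepsilon c .
\end{equation}

We call $(a,b,c)$ {\it scattering data} if $a$ is admissible, $b$ is measurable on $\partial\Pi$ with $|b|^2=1-|a|^2$, $c\in{\cal Q}(\theta)$, and eq.(\ref{bc}) holds. We identify $(a,b,c)$ with $(-a,-b,-c)$, which amounts to changing the sign of $\psi$.

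\begin{theorem}\label{main}
For $\varepsilon=\pm1$, the map $S\mapsto(a,b,c)$ is a bijection from $\X$ onto the set of all scattering data. The energy $H(S)$ equals the right side of eq.(\ref{trace}).
\end{theorem}

The statement on $H$ has been proved. The bijection is established in the next two sections.

\section{Factorization problem}

Given scattering data, we seek a bounded matrix $F=(\phi,\psi)$ on $\Pi$ with
\begin{equation}\label{prob}
\det F=a,\qquad F^*F=\Gamma_0\ \ {\rm on}\ \partial\Pi,\qquad \phi\equiv c\psi .
\end{equation}
Two classical theorems are needed.
\begin{itemize}
\item A bounded positive matrix $\Gamma$ on the boundary, with integrable $\ln\det\Gamma$, equals $F_0^*F_0$ for a bounded $F_0$ with outer determinant\cite{WM}.
\item A closed subspace of the Hardy space ${\sf H}^2$ of rows, which is invariant under bounded multipliers and contains $\theta{\sf H}^2$, equals ${\sf H}^2B$ for a square inner matrix $B$\cite{Lax}.
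\end{itemize}

\begin{lemma}\label{fac}
Problem (\ref{prob}) has exactly two solutions $\pm F$ satisfying eq.(\ref{sym}). Their columns have no nonconstant inner divisors. If a bounded $\tilde F$ satisfies the last two conditions in (\ref{prob}), then $\tilde FF^{-1}$ is holomorphic with norm at most $1$.
\end{lemma}

\noindent{\it Proof. Uniqueness.} Up to sign, the entries of $\tilde F\adj F$ are $\tilde\phi_i\psi_j-\tilde\psi_i\phi_j$. Multiplying by $v$ and using both congruences, we find
\begin{equation}\label{adj}
\tilde F\adj F\equiv0 .
\end{equation}
So $G=\tilde FF^{-1}$ is a bounded matrix divided by the outer function $a/\theta$. It is unitary on $\partial\Pi$, and Smirnov's principle gives $\|G\|\le1$. If also $\det\tilde F=a$, then $\det G=1$. Thus $G$ is unitary throughout $\Pi$, and hence constant. The solution of (\ref{prob}) is therefore unique up to a left factor in $SU(2)$.

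{\it Existence.} Write $\Gamma_0=F_0^*F_0$ with $\det F_0=a/\theta$, and put $w=F_0(v,-u)^T$. Multiplication by $\adj F_0$ shows that $\theta,w_1,w_2$ have no common inner divisor. The rows $f\in{\sf H}^2$ with $fw\in\theta{\sf H}^2$ form a subspace ${\sf H}^2B$, and $Bw\equiv0$.

This subspace contains $(\theta,0)$, $(0,\theta)$ and $(w_2,-w_1)$. Hence $\det B$ divides their minors $\theta^2,\theta w_1,\theta w_2$, and so divides $\theta$. Conversely, $(\det B)w=(\adj B)Bw\equiv0$ shows that $\theta$ divides $\det B$. We may thus take $\det B=\theta$, and $F=BF_0$ solves (\ref{prob}).

Suppose an inner $q$ divides one column of $F$. It divides $\theta$, and so, by the congruence, it divides the other column. It then divides $B$, and hence $\theta,w_1,w_2$. So $q$ is constant.

{\it Symmetry.} By eqs.(\ref{asym}) and (\ref{bc}), the matrices $\sigma_3F(\lambda+2K)D$ and $\sigma_3F^\tau D$ also solve (\ref{prob}). Therefore
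\[
F(\lambda+2K)=UFD,\qquad F^\tau=WFD,
\]
with constant unitary $U,W$ and $\det U=-1$. Since $\tau$ is an involution commuting with the shift, $\bar WW=I$ and $\bar UW=WU$.

Replacing $F$ by $AF$, with $A$ unitary, changes $U$ to $AUA^{-1}$ and $W$ to $\bar AWA^{-1}$. As $W$ is symmetric and unitary, $W=A^TA$ for some unitary $A$, and so we can make $W=I$. Then $U$ is a real reflection, and a real rotation makes $U=\sigma_3$. Finally $A={\rm diag}(1,i)$ gives $U=W=\sigma_3$.

The determinant is now $\gamma a$ with $|\gamma|=1$, and $F^\tau=\sigma_3FD$ forces $\gamma=\pm1$. If $\gamma=-1$, we multiply by $\sigma_3$. The left factors in $SU(2)$ that preserve eq.(\ref{sym}) are real and diagonal, hence equal to $\pm I$. \hfill$\Box$

The use of outer functions for uniqueness follows the theory of the $SU(2)$ nonlinear Fourier series\cite{Tsai,ALMTW}. The last step is particular to the elliptic case: the two symmetries fix the frame in spin space.

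\section{Reconstruction of the spin}

For each real $x$, apply Lemma~\ref{fac} to $(a,e^{2ikx}b,e^{2ikx}c)$, and call the result $\pm F(x)$. By eqs.(\ref{sym}), (\ref{gram}) and (\ref{cong}), the Jost matrix of any field with data $(a,b,c)$ is $\pm F(x)$, after a change of sign of $\psi$ if needed. The Jost matrix is continuous in $x$ and determines $L$. This proves injectivity.

For surjectivity we recover $L$ from its transfer matrix, in the spirit of Potapov's multiplicative integrals\cite{Pot}. Put
\[
Y(x)=F(x)e^{-ikx\sigma_3},\qquad T=Y(x+d)Y(x)^{-1}.
\]
For $d>0$, the matrix $F(x+d)\,{\rm diag}(1,e^{2ikd})$ satisfies the last two conditions of the problem at $x$. By Lemma~\ref{fac}, $T$ is holomorphic and obeys eq.(\ref{T}). As $\det T=1$, the same holds for $d<0$.

On $\partial\Pi$ we have $T\in SU(2)$, and in $\Pi$ we have $T(\lambda+2K)=T^\tau=\sigma_3T\sigma_3$. So the reflection $T(\lambda)=\sigma_2\overline{T(\bar\lambda)}\sigma_2$ continues $T$ to $\mathbb C\setminus\Lambda$, with
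\[
T(\lambda+2iK')=\sigma_1T\sigma_1,\qquad \|T\|\le e^{|d||k|}.
\]

Write $T=T_0+\sum T_j\sigma_j$. Under shifts in $\Lambda$, $T_j$ changes sign exactly as $\omega_j$ does. The residue theorem on $\mathbb C/\Lambda$ gives, for small $d$,
\[
T_j(\lambda)=\frac1{2\pi i\rho}\oint_{|\mu|=|d|}\omega_j(\lambda-\mu)T_j(\mu)\,d\mu .
\]
On this circle $T$ is bounded independently of $x$ and $d$. Hence $T_j=t_j\omega_j(\lambda)+O(d^2)$, where $t_j=O(d)$ does not depend on $\lambda$. The estimate is uniform in $x$ and locally uniform in $\lambda$. From $T_0^2-\sum T_j^2=1$ we get $T_0=\pm1+O(d^2)$, with one sign on each connected compact set.

Fix $\lambda_0\in\Pi$ with $a\omega_1\omega_2\omega_3\ne0$, and choose the signs of $F(x)$ so that $Y(x,\lambda_0)$ is continuous. Then
\[
T=I+\sum_jt_j\omega_j\sigma_j+O(d^2),
\]
so $Y$ is locally Lipschitz in $x$. Wherever $Y(x,\lambda_0)$ is differentiable, $t_j/d$ has a limit $-iS_j(x)$. Thus $Y_x=LY$ for all $\lambda$, with $L$ as in eq.(\ref{pair}). Unitarity for real $\lambda$ shows that $S$ is real. Eq.(\ref{T}) at $\lambda=-is$ gives $|\bh|\le y$, and hence $|S|\le1$.

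The columns of $F(x)$ have norm at most $1$ and determinant $a$. By Lemma~\ref{low}, $S$ is a unit field of finite energy.

It remains to identify its data. Since $\phi$ is bounded at $-\infty$, it equals $q(\lambda)$ times the Jost solution (Appendix A). Here $|q|\le1$, and $|q|=1$ on $\partial\Pi$ because both vectors have unit norm there. So $q$ is inner, and it is constant by Lemma~\ref{fac}. If $S_3(-\infty)$ were $-1$, the Jost solution would tend to $(0,1)^T$, contrary to eq.(\ref{sym}). Hence $S_3(-\infty)=1$, and eq.(\ref{sym}) also gives $q=\pm1$. In the same way $S_3(+\infty)=\varepsilon$, and $\psi$ is the Jost solution up to sign. So $S\in\X$ has the prescribed data, and Theorem~\ref{main} is proved.

\section{Lie-Poisson bracket}

Fix $\mu\in\Pi$ with $a(\mu)\ne0$, and put $N_j=\det(\sigma_j\phi,\psi)/a$ at $\mu$. Products such as $\omega N$ are taken componentwise. By Appendices A and B,
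\begin{equation}\label{N}
\nabla\ln a(\mu)=-i\omega(\mu)N,\qquad N_x=2(\omega(\mu)S)\times N,
\end{equation}
with $N_1,N_2\in L^2$ and $N-S\to0$ at both ends.

For distinct $i,j,l$ we have the addition formula
\begin{equation}\label{add}
\omega_i(\lambda-\mu)\omega_j(\lambda)-\omega_l(\lambda-\mu)\omega_j(\mu)=-\omega_l(\lambda)\omega_i(\mu).
\end{equation}
Indeed, both sides have the same poles and residues in $\lambda$, and both change sign as $\omega_l$ does. If $\hat N$ solves the second equation in (\ref{N}) at $\lambda$, this formula gives
\begin{equation}\label{bdry}
S\cdot\big(\omega(\lambda)\hat N\times\omega(\mu)N\big)=-\frac12\,\partial_x\sum_j\omega_j(\lambda-\mu)\hat N_jN_j .
\end{equation}
Integration yields $\{a(\lambda),a(\mu)\}=0$.

Flows generated by $\ln a$ were used for the Korteweg-de Vries equation by Killip and Vi\c san\cite{KV}. Here, for $\zeta\in\mathbb C$, the flow of $\re(\zeta\ln a(\mu))$ is
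\begin{equation}\label{gflow}
S_t=\re\big(i\zeta\,S\times\omega(\mu)N\big).
\end{equation}
By eqs.(\ref{N}) and (\ref{add}), it implies $L_t=M_x-[L,M]$ with
\[
M=\frac14\sum_j\big[\zeta\omega_j(\lambda-\mu)N_j-\bar\zeta\omega_j(\lambda-\bar\mu)\bar N_j\big]\sigma_j .
\]
Both this $M$ and the one in eq.(\ref{pair}) are anti-Hermitian on $\partial\Pi$. Both tend to $\frac i2\Omega S_3\sigma_3$ as $x\to\pm\infty$, where respectively
\begin{equation}\label{Om}
\Omega=\frac{\zeta\omega_3(\lambda-\mu)-\bar\zeta\omega_3(\lambda-\bar\mu)}{2i},\qquad \Omega=4\omega_1\omega_2 .
\end{equation}

Since $e^{-i\Omega t}$ is unbounded in $\Pi$, we must say how it acts on $c$. By $u'/v'=e^{-i\Omega t}u/v$ we mean that $(u'v-e^{-i\Omega t}uv')/\theta$ is bounded outside every $\delta$-neighborhood of the poles of $\Omega$. At the zeros of $a$ this is ordinary multiplication of Taylor series.

The condition determines $u'/v'$. For two solutions, $f=(u'v''-u''v')v$ is bounded, and $f/\theta$ is bounded away from the poles. So off the poles, the zeros and the singular measure of $\theta$ are contained in those of $f$. At the poles $\theta$ has neither zeros nor mass. Hence $f\equiv0$.

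\begin{theorem}\label{flow}
Eq.(\ref{gflow}) has a unique global flow on the set $a(\mu)\neq0$ in $\X$. Along this flow, and along every solution of eq.(\ref{LL}) that is continuous in $\X$ with $\|S_{xx}\|_2$ locally bounded,
\begin{equation}\label{lin}
a(t)=a(0),\qquad b(t)=e^{-i\Omega t}b(0),\qquad c(t)=e^{-i\Omega t}c(0),
\end{equation}
with the corresponding $\Omega$ of eq.(\ref{Om}).
\end{theorem}

\noindent{\it Proof.} Solve $Z_t=MZ$ with $Z(x,0)=I$. The matrix $Z_x-L(t)Z+ZL(0)$ solves the same linear equation in $t$ and vanishes initially, so it is zero. Thus $Z$ carries solutions of the spectral problem at time $0$ to solutions at time $t$. By dominated convergence, $Z\to\exp(\frac i2\Omega tS_3\sigma_3)$ as $x\to\pm\infty$. Uniqueness of the Jost solutions gives
\[
F(t)=Z\,F(0)\,e^{-i\Omega t\sigma_3/2},
\]
where the argument of $F$ is now the time. As $\det Z=1$ and $Z$ is unitary on $\partial\Pi$, the laws for $a$ and $b$ follow. At $x=0$,
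\[
F(t)\,(v,-e^{-i\Omega t}u)^T=e^{-i\Omega t/2}Z\,F(0)\,(v,-u)^T .
\]
The right side is $\theta$ times a vector bounded away from the poles. Applying the constant row that defines $c(t)$ gives the law for $c$. Existence of the flow is proved in Appendix B. \hfill$\Box$

Solutions of eq.(\ref{LL}) in this class are constructed in Ref.~\onlinecite{dLG}. Taking $\zeta=1$ and $\zeta=-i$, we obtain on the whole energy space
\begin{equation}\label{ab}
\{a(\mu),b(\lambda)\}=\omega_3(\mu-\lambda)\,a(\mu)b(\lambda),
\end{equation}
where the bracket means the derivative of $b$ along the flow.

\section{Action-angle variables in continuous spectrum}

The angle is $Q=\arg b$, defined on the part of $(0,2K)$ where $P>0$. For $g=\ln|a(\mu)|$, Theorem~\ref{flow} gives $Q_t=\im\omega_3(\mu-\lambda)$. For $g=H$ it gives $Q_t=-4\omega_1\omega_2$. By eqs.(\ref{PJ}) and (\ref{trace}), in both cases
\[
Q_t=-\delta g/\delta P(\lambda).
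\]
This is the sense in which $\{P(\lambda),Q(\lambda')\}=-\delta(\lambda-\lambda')$ holds for all fields of finite energy.

Every choice of actions of finite energy is attained. Indeed, $Q$ is free, and eq.(\ref{bc}) has the solution $c=1$ if $\varepsilon=-1$. If $\varepsilon=1$, it has the solution $c=i\cos(\pi(\lambda+iK')/2K-s_0)$, with a real $s_0$ chosen to avoid the zeros of $a$. By Theorem~\ref{main}, the abelian group
\[
\{e^{iQ}\}\times\{\gamma\in{\cal Q}(\theta):\ \gamma(\lambda+2K)=\gamma^\tau=\gamma\}
\]
acts freely and transitively on each level set of the actions, by multiplication of $b$ and $c$.

Put $z=\sqrt{4\omega_1\omega_2P}\,e^{iQ}\in L^2(0,2K)$, and write $c_n=c(\lambda_n)$.

\begin{theorem}\label{homeo}
Let $S^l,S\in\X$. Suppose that all of them have $\nu=0$ and the same finite number of zeros per period, all simple. Then $S^l\to S$ if and only if, for suitable signs of the data, $z^l\to z$ in $L^2$, $\lambda_n^l\to\lambda_n$, $c_n^l\to c_n$, and $a^l\to a$ at one point where $a\neq0$.

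In particular, consider the fields with outer $a$, normalized by $a>0$ on the middle line. The map $S\mapsto z$ is a homeomorphism of this set onto $L^2(0,2K)$, and $H=\|z\|_2^2$.
\end{theorem}

\noindent{\it Proof.} If $S^l\to S$, then $F^l\to F$ locally uniformly (Appendix A), so $a$, $\lambda_n$ and $c_n$ converge. The boundary values of the columns converge weakly in $L^2$ of harmonic measure. They have unit norm, so they converge strongly. Hence $z^l\to z$ in measure. Eq.(\ref{trace}) gives $\|z^l\|_2\to\|z\|_2$, and so $z^l\to z$ in $L^2$.

Conversely, suppose the data converge. Then $a^l\to a$ locally uniformly, $b^l\to b$ in measure, and $H(S^l)\to H(S)$. Any subsequential limit $\tilde F$ of $F^l(x)$ has determinant $a$, and satisfies eqs.(\ref{sym}) and (\ref{cong}). By weak convergence $\tilde F^*\tilde F\le\Gamma_x$ on $\partial\Pi$, and equality holds because the determinants agree. So $\tilde F=\pm F(x)$ by Lemma~\ref{fac}.

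The $S^l$ are equicontinuous. By the last paragraph, any locally uniform limit has the same transfer matrix as $S$, and so equals $S$. Thus $(S_x^l,S_1^l,S_2^l)$ converges weakly in $L^2$. It converges strongly because the energies converge, and this is convergence in $\X$. \hfill$\Box$

\section{Action-angle variables in discrete spectrum}

Let $\lambda_m,\lambda_n$ be simple zeros in one period of any $S\in\X$. Nothing is assumed about the rest of the spectrum. By Appendix A, these zeros and the constants $c_m,c_n$ are smooth functions near $S$. Theorem~\ref{flow} gives
\[
\{\ln a(\mu),\lambda_n\}=0,\qquad \{\ln a(\mu),\ln c_n\}=\omega_3(\mu-\lambda_n).
\]
The residue of $\{\ln a(\mu),f\}$ at $\mu=\lambda_m$ is $-\{\lambda_m,f\}$. This determines the brackets of $\lambda_m$ with $\lambda_n$ and $c_n$.

For the remaining bracket, let $\Theta$ be a solution at $\lambda_n$ with $\det(\Psi,\Theta)=1$. For a compactly supported variation at fixed $\lambda$,
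\[
\delta\Phi-c_n\delta\Psi=c_n\int T(x,x')\,\delta L\,\Psi\,dx' .
\]
Vary $\Phi=c_n\Psi$, and take the determinant with $\Theta$. We obtain
\[
\nabla\ln c_n=-i\omega(\lambda_n)\hat N+{\rm const}\cdot\nabla\lambda_n,\qquad \hat N_j=\det(\sigma_j\Psi,\Theta).
\]
By Appendix A, $\hat N_1,\hat N_2\in L^2$, and $\hat N\to\mp S(\pm\infty)$ as $x\to\pm\infty$. So the formula extends to all variations by density. For $m\ne n$ the terms with $\nabla\lambda_m$ and $\nabla\lambda_n$ contribute nothing, and the two boundary terms from eq.(\ref{bdry}) cancel. Altogether,
\begin{equation}
\{\lambda_m,\lambda_n\}=0,\qquad\{\ln c_m,\ln c_n\}=0,\qquad\{\lambda_m,\ln c_n\}=-\rho\,\delta_{mn}.
\end{equation}

A zero on the middle line is a domain wall. There $c_n$ is real or imaginary by eq.(\ref{bc}), and the canonical pair is $(\re\lambda_n/\rho,\ln|c_n|)$. A pair of zeros $\lambda_n,\tau\lambda_n$ off that line is a breather, with the complex canonical pair $(\lambda_n/\rho,\ln c_n)$.

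\section{Approximation by solitons}

Trace formulas are known to control the stability of multi-solitons of other equations\cite{KV2,KT2}. Here they give the following estimate.

\begin{theorem}\label{approx}
Let $S\in\X$ have data $(a,b,c)$. Let $a=a_0a_1$, where $a_0$ is inner and admissible with the same $\varepsilon$, and $a_1$ is admissible with $a_1(-iK')\ge0$. Let $S^0$ be the field with data $(a_0,0,c)$, where $c$ is taken modulo $a_0$. Then
\[
\sup_x|S-S^0|\le C\sqrt{\HH(a_1)},
\]
with $C$ depending only on $J$.
\end{theorem}

\noindent{\it Proof.} Put $E=\HH(a_1)$, which we may assume small. Fix $x$. Eq.(\ref{adj}), taken modulo $a_0$, shows that $G=F(F^0)^{-1}$ is bounded. It satisfies $\det G=a_1$ and $G(\lambda+2K)=G^\tau=\sigma_3G\sigma_3$.

On $\partial\Pi$ the matrix $F^0$ is unitary, so $\|G\|^2=2$ in the Hilbert-Schmidt norm. Julia's lemma\cite{Gar} gives $1-|a_1(-is)|\le CEs$ for $0<s\le K'$. Hence, for $\mu=-is$,
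\[
\int_{\partial\Pi}\|G-G(\mu)\|^2\,p(\mu,\cdot)=2-\|G(\mu)\|^2\le2-2|a_1(\mu)|\le CEs .
\]
By Harnack's inequality, $\|G(-is')-G(-is)\|\le C\sqrt{Es}$ for $s/2\le s'\le s$. Summing over dyadic scales, we see that $G(-is)$ is within $C\sqrt E$ of $G_*=G(-iK')$.

Harnack's inequality also puts $G(2K-iK')=\sigma_3G_*\sigma_3$ within $C\sqrt E$ of $G_*$. So the off-diagonal entries of $G_*$ are $O(\sqrt E)$. Its diagonal entries $g_1,g_2$ are real, with $g_1^2+g_2^2\le2$ and $g_1g_2=1+O(E)$. Therefore $G(-is)=\pm I+O(\sqrt E)$. Since $\phi=G\phi^0$, the vectors $\bn$ of the two fields differ by $O(\sqrt E)$. Let $s\to0$ and use Lemma~\ref{up}. \hfill$\Box$

Along a solution as in Theorem~\ref{flow}, $a_0$ and $a_1$ are constant. The bound therefore holds at all times, and the angles of $S^0$ move by eq.(\ref{lin}).

Suppose in particular that $S(0)$ is close in $\X$ to a field with $b=0$, $\nu=0$ and finitely many zeros per period. Form $a_0$ from the nearby zeros of $a$. Then $\HH(a_1)=H-\HH(a_0)$ is small. This gives uniform stability in the supremum norm for any number of walls and breathers, multiple zeros included.

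\section{Concluding remarks}

The variables $P,Q$ and the continuous part of the Hamiltonian in Ref.~\onlinecite{HCYX} are confirmed. The kernel proposed there for $\{a,b\}$, however, equals $-\frac12(\omega_1+\omega_2)(\lambda-\lambda')$ by eq.(\ref{add}). It changes sign under a shift by $2K$, whereas $\{a,b\}/(ab)$ is periodic. Eq.(\ref{ab}) shows that Sklyanin's kernel $\omega_3$, which was questioned there, is correct up to sign conventions.

The actions of Refs.~\onlinecite{Skl,HCYX} do not suffice in the energy space. By Theorem~\ref{main}, there are fields with $b=0$, no zeros and $\nu\neq0$. They have positive energy, although all their usual actions are those of the ground state. Real zeros of $a$, multiple zeros, and infinitely many solitons with arbitrary norming constants also occur.

Two matters are not treated here. We do not define the bracket of a continuous angle with another angle for general finite-energy fields; for rapidly decreasing fields see Ref.~\onlinecite{Skl}. Nor do we study the Cauchy problem for eq.(\ref{LL}) when $S_{xx}\notin L^2$.

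\appendix

\section{}

Put $q_\pm=\omega_1S_1\pm i\omega_2S_2$. Near $-\infty$ we have $q_\pm\in L^2$ and $0\le1-S_3\le S_1^2+S_2^2\in L^1$. The equations for $\phi$ are
\begin{align*}
\phi_1(x)&=1+\int_{-\infty}^x\big[ik(1-S_3)\phi_1-iq_-\phi_2\big]dx',\\
\phi_2(x)&=-\int_{-\infty}^xe^{2ik(x-x')}\big[ik(1-S_3)\phi_2+iq_+\phi_1\big]dx'.
\end{align*}
By the inequalities of Cauchy-Schwarz and Young, they define a contraction in $L^\infty\times L^2$ on a sufficiently distant half-line. This holds locally uniformly in $\lambda\in\Pi$ and in $S$. The Neumann series shows that $\phi$ is holomorphic in $\lambda$ and smooth in $S$, and that $\phi\to(1,0)^T$. Any other solution with $e^{ikx}\tilde\Phi$ bounded at $-\infty$ has zero Wronskian with $\Phi$, and so is a multiple of it. The construction of $\psi$ is the same.

Now let $\chi$ be any solution of $\chi_x=(L+ik)\chi$. It is bounded near $+\infty$ by eq.(\ref{T}). Its component $w$ along $\psi(+\infty)$ satisfies
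\[
w_x=2ikw+O(|S-S(+\infty)|).
\]
So $w$ is square integrable near $+\infty$ and tends to zero. In particular $|\phi|\to|a|$.

If $\det(\chi,\psi)\neq0$, it follows that the vector $\det(\sigma\chi,\psi)/\det(\chi,\psi)$ tends to $S(+\infty)$, and that its first two components are square integrable near $+\infty$. The corresponding statements hold at $-\infty$. Since $\det(\sigma_j\chi,\psi)$ is symmetric in $\chi$ and $\psi$, these give the stated properties of $N$ and $\hat N$.

\section{}

For two fields in $\X$, differentiation of $\det(\tilde\Phi,\Psi)$ in $x$ gives
\[
\tilde a-a=\int\det\big((\tilde L-L)\tilde\Phi,\Psi\big)dx .
\]
This proves the first equation in (\ref{N}). The second follows from $N_{jx}=\det([\sigma_j,L]\phi,\psi)/a$.

The Green function of $\partial_x-L$ at $\mu$ is
\[
R(x,x')f=\frac1a\begin{cases}\Psi(x)\det(\Phi(x'),f),&x>x',\\ \Phi(x)\det(\Psi(x'),f),&x<x'.\end{cases}
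\]
It satisfies $\|R\|\le e^{-|x-x'|\im k}/|a|$ and $N_j=-{\rm tr}\,\sigma_jR(x,x\pm0)$.

Replace $S$ by $S+\eta$, with $\eta$ in a small ball of $H^1$ whose radius depends only on $\mu$ and $|a(\mu)|$. The series $R+R\,\delta L\,R+\cdots$ converges to the new Green function. It shows that the change of $N$ is a Lipschitz function of $\eta$ with values in $L^2\cap L^\infty$. By eq.(\ref{N}), it is also Lipschitz with values in $H^1$.

Thus the right side of eq.(\ref{gflow}) is a Lipschitz vector field in $H^1$ on this ball. Its Lipschitz constant is controlled by $\mu$, $\zeta$, $|a(\mu)|$ and $H$. It is pointwise orthogonal to $S$, so Picard's theorem gives a unique local flow in $\X$. Along this flow $a$ is constant by eq.(\ref{lin}), and hence so is $H$ by Lemma~\ref{up}. The Lipschitz constant is therefore uniform along an orbit, and $\|S_t\|_{H^1}$ grows at most exponentially. The flow is global.

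\end{document}
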